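\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\fl}{fl}
\allowdisplaybreaks

\begin{document}
\title[Nonlocal equations with general L\'evy kernels]{Regularity theory for fully nonlinear nonlocal equations with general L\'evy kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B65; 35D40; 35R09; 47G20}
\keywords{Regularity; viscosity solution; Isaacs equation; Bellman equation; singular L\'evy measure; Ishii--Lions method}

\begin{abstract}
We study Isaacs and Bellman equations of order $\sigma\in(0,2)$ whose kernels are arbitrary symmetric L\'evy measures with symbol comparable to $|\xi|^\sigma$. The measures need not be homogeneous and may be purely atomic. We prove interior $C^{1,\alpha}$ estimates for Isaacs equations and an Evans--Krylov type $C^{\sigma+\alpha}$ estimate for Bellman equations. No nonlocal Krylov--Safonov estimate is used. The proofs rest on a form of the Ishii--Lions method that requires no cone condition on the kernels.
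\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

We are concerned with the interior regularity of viscosity solutions to the nonlocal Isaacs equation
\begin{equation}
\label{main}
\inf_b\sup_a\bigl\{L_{K_{ab}}u(x)+c_{ab}(x)\bigr\}=0\quad\text{in } B_1\subset\R^N .
\end{equation}
Here $a,b$ run over arbitrary index sets,
$$
L_Ku(x)=\frac12\int_{\R^N}\bigl(u(x+y)+u(x-y)-2u(x)\bigr)\,K(dy),
$$
and the kernels belong to the class $\K=\K(\sigma,\lambda,\Lambda)$, $\sigma\in(0,2)$, of nonnegative even Borel measures on $\R^N\setminus\{0\}$ such that
\begin{equation}
\label{ell}
K(B_{2r}\setminus B_r)\le(2-\sigma)\Lambda r^{-\sigma},\qquad
\int_{B_r}|e\cdot y|^2\,K(dy)\ge\lambda r^{2-\sigma}
\end{equation}
for all $r>0$ and all unit vectors $e$. If $b$ takes only one value, \eqref{main} is the Bellman equation
\begin{equation}
\label{bell}
\sup_a\bigl\{L_{K_a}u(x)+c_a(x)\bigr\}=0\quad\text{in } B_1 .
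\end{equation}
Up to the values of the constants, \eqref{ell} says exactly that the symbol of $-L_K$ is comparable to $|\xi|^\sigma$, see \cite{FR24a,FR24b}. Thus $\K$ is the most general class of symmetric kernels that are elliptic of order $\sigma$. It contains, for instance,
\begin{equation}
\label{atom}
K=(2-\sigma)\sum_{k\in\mathbb Z}\sum_{i=1}^N2^{-k\sigma}\bigl(\delta_{2^ke_{k,i}}+\delta_{-2^ke_{k,i}}\bigr),
\end{equation}
where $(e_{k,i})_i$ is an orthonormal basis that may change freely with $k$.

For kernels that are pointwise comparable to $|y|^{-N-\sigma}$, the theory is due to Caffarelli and Silvestre. Under some smoothness of the kernels they obtained $C^{1,\alpha}$ estimates for Isaacs equations \cite{CS09,CS11} and $C^{\sigma+\alpha}$ estimates for Bellman equations \cite{CS11b}. The smoothness was removed by Kriventsov \cite{Kri13} and Serra \cite{Ser15a,Ser15b}. Schwab and Silvestre \cite{SS16} reached $C^{1,\alpha}$ estimates for Isaacs equations whose kernels are bounded below only on a set of positive density in each annulus. All these results depend on a H\"older estimate or a weak Harnack inequality for linear equations with measurable coefficients.

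In the class $\K$, the linear theory is well developed for constant coefficients \cite{RS16,FR24a}, and for coefficients that are H\"older continuous or have small oscillation \cite{FR24b}. For measurable coefficients, the H\"older estimate under \eqref{ell} is posed as an open question by Fern\'andez-Real and Ros-Oton \cite{FR24b}; see also \cite[Section 1.1]{SS16}. The usual route to nonlinear equations is therefore not available. The Bernstein technique \cite{CDV22,RTW25} offers another route, but it requires kernels with a regular density.

A third route is the method of Ishii and Lions \cite{IL90}, brought to nonlocal equations in \cite{BCI11,BCCI12}. Our starting point is its use by Fang, Kinnunen and Zhang \cite{FKZ25}, who extend work of Imbert and Silvestre \cite{IS13} and of dos Prazeres and Topp \cite{PT21} on degenerate equations. They double the variables with the modulus $t-\frac14t^{1+\kappa}$, pass from H\"older to Lipschitz continuity by a bootstrap, and prove compactness estimates that do not depend on an affine function subtracted from the solution. Gradient regularity then follows, for $\sigma$ close to $2$, by comparison with a second order equation. Two steps of this scheme fail in $\K$. The doubling argument needs the kernel to charge a thin cone about a prescribed direction, which \eqref{atom} need not do; such a condition is still assumed in recent work \cite{CLLT26}. Moreover, for $\sigma$ away from $2$ there is no regular limit equation to compare with.

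We overcome both obstacles. To our knowledge, neither of the following theorems was known under \eqref{ell} alone. Write $[g]_{\gamma,E}=\sup_{x\ne y\in E}|g(x)-g(y)|/|x-y|^\gamma$, so that $[g]_{0,E}=\osc_Eg$, and put
$$
M_\gamma=\|u\|_{L^\infty(\R^N)}+[u]_{\gamma,\R^N}+\sup_{a,b}\,[c_{ab}]_{\gamma,B_1}.
$$
For $1<\beta<2$, $C^\beta$ stands for $C^{1,\beta-1}$.

\begin{theorem}
\label{thm1}
Let $\sigma_0\in(0,1]$. There is $\bar\alpha\in(0,1)$, depending only on $N,\sigma_0,\lambda,\Lambda$, with the following property. Let $\sigma\in[\sigma_0,2)$ and $\gamma\in[0,1]$, and let $u$ be a viscosity solution to \eqref{main} under the conditions $(A_1)$--$(A_3)$ of Section \ref{sec2}. If
$$
0<\beta\le\min\{\sigma+\gamma,\,1+\bar\alpha\},\qquad\beta\ne1,
$$
then
$$
\|u\|_{C^\beta(B_{1/2})}\le CM_\gamma .
$$
The constant $C$ depends only on $N,\sigma,\lambda,\Lambda,\beta,\gamma$, and it stays bounded as $\sigma\to2$.
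\end{theorem}

\begin{remark}
For $\sigma>1$ and $\gamma=0$, this is a $C^{1,\alpha}$ estimate in terms of $\|u\|_{L^\infty(\R^N)}$ and $\sup\osc c_{ab}$ only. For $\sigma\le1$ and $\gamma>0$ one can take $\beta>\sigma$, so the integrals in \eqref{main} converge absolutely. The bound $\beta\le\sigma+\gamma$ is necessary already for the fractional Laplacian.
\end{remark}

For Bellman equations we get past the order of the operator also when $\sigma>1$. This extends the estimate of \cite{CS11b,Ser15b}, for kernels independent of $x$, to the whole class $\K$.

\begin{theorem}
\label{thm2}
Let $\sigma\in(1,2)$. There is $\alpha_*\in(0,2-\sigma)$, depending only on $N,\sigma,\lambda,\Lambda$, with the following property. Let $\gamma\in[0,\alpha_*]$, and let $u$ be a viscosity solution to \eqref{bell} under the conditions $(A_1)$--$(A_3)$. Then
$$
\|u\|_{C^{\sigma+\gamma}(B_{1/2})}\le CM_\gamma ,
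$$
where $C$ depends only on $N,\sigma,\lambda,\Lambda,\gamma$.
\end{theorem}

\begin{remark}
The case $\gamma=0$ is the optimal $C^\sigma$ estimate for bounded data. For $\gamma>0$, some regularity of $u$ outside $B_1$ is needed even for kernels comparable to $|y|^{-N-\sigma}$, see \cite{Ser15b}. We do not obtain constants in Theorem \ref{thm2} that are uniform as $\sigma\to2$, and we do not treat kernels depending on $x$.
\end{remark}

The proofs have three new points. First, at a maximum of the doubled function, the concavity of the modulus produces a ball on which a nonnegative supersolution is large. We carry this information back to the maximum point with a barrier, so the kernel never has to charge the ball. Second, a Lipschitz function is almost affine on some ball of definite size, and the Ishii--Lions estimate makes its gradient almost constant there. The same barrier then reduces the oscillation of the gradient, without any estimate in measure. Third, blow-up limits of \eqref{bell} are convex. All kernels of $\K$ act on a convex function in a comparable way, and a hole-filling argument applies.

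Several ideas are borrowed. The passage from uniform to Lipschitz closeness to a plane by the Ishii--Lions method appears in \cite{GJS25}. Affine approximation on a ball of definite size is classical, see \cite{BJLPS99}. The blow-up procedure is that of Serra \cite{Ser15a,Ser15b}, and the proof of convexity is in the spirit of Caffarelli's argument for the obstacle problem \cite{Caf98}.

Section \ref{sec2} contains the assumptions, the inequalities for difference quotients and the barrier argument. The Ishii--Lions estimate is proved in Section \ref{sec3}, Theorem \ref{thm1} in Section \ref{sec4}, and Theorem \ref{thm2} in Section \ref{sec5}.

\section{Preliminaries}
\label{sec2}

We fix $\sigma_0\in(0,1]$ and take $\sigma\in[\sigma_0,2)$. A constant is called universal if it depends only on $N,\sigma_0,\lambda,\Lambda$. Our assumptions are as follows.
\begin{itemize}
\item[$(A_1)$] Every $K_{ab}$ belongs to $\K(\sigma,\lambda,\Lambda)$.
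\item[$(A_2)$] The function $u$ is bounded and continuous in $\R^N$, and $[u]_{\gamma,\R^N}<\infty$.
\item[$(A_3)$] The functions $c_{ab}:B_1\to\R$ satisfy $\sup_{a,b}[c_{ab}]_{\gamma,B_1}<\infty$.
\end{itemize}
Dividing $u$ and the $c_{ab}$ by a constant, we may assume that $M_\gamma\le1$. Such a solution is called normalized. We write
$$
\Delta_hu=u(\cdot+h)-u,\qquad \Delta_h^2u=u(\cdot+h)+u(\cdot-h)-2u,
$$
$$
L_K^R\varphi(x)=\frac12\int_{B_R}\Delta_y^2\varphi(x)\,K(dy),
$$
and we use the convention $|h|^0=1$. Summing \eqref{ell} over dyadic annuli gives
\begin{equation}
\label{mom}
\int_{B_r}|y|^2\,K(dy)\le6\Lambda r^{2-\sigma},\qquad K(\R^N\setminus B_r)\le C(2-\sigma)r^{-\sigma},
\end{equation}
with $C$ universal. We say that $\varphi$ touches $v$ from above at $x$ in a set $E$ if $\varphi(x)=v(x)$ and $\varphi\ge v$ in $E$.

\begin{definition}[viscosity solutions]
\label{def1}
A bounded function $u\in C(\R^N)$ is a viscosity subsolution to \eqref{main} if
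$$
\inf_b\sup_a\Bigl\{L^\delta_{K_{ab}}\varphi(x)+\int_{\R^N\setminus B_\delta}\bigl(u(x+y)-u(x)\bigr)K_{ab}(dy)+c_{ab}(x)\Bigr\}\ge0
$$
whenever $\varphi\in C^2(\R^N)$ touches $u$ from above at $x$ in a ball $B_\delta(x)\subset B_1$. Supersolutions are defined with touching from below and the opposite inequality. A viscosity solution has both properties.
\end{definition}

It is convenient to use truncated extremal operators. For $0<R<\infty$ let
$$
\M_R^+\varphi=\sup_{K\in\K}L_K^R\varphi,\qquad \M_R^-\varphi=\inf_{K\in\K}L_K^R\varphi .
$$
These are continuous functions if $\varphi\in C^2(\R^N)$. For $v\in C(\R^N)$ and $g\in C(\Omega)$, the inequality $\M_R^+v\ge-g$ in $\Omega$ means that $\M_R^+\varphi(x)\ge-g(x)$ whenever $\varphi\in C^2(\R^N)$ touches $v$ from above at $x\in\Omega$ in $B_R(x)$. The inequality $\M_R^-v\le g$ means $\M_R^+(-v)\ge-g$. For $R<R'\le\infty$ we define the tails
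$$
T_{R,R'}[v](x)=(2-\sigma)\Lambda\sum_{k\ge0,\ 2^kR<R'}(2^kR)^{-\sigma}\osc_{B_{2^{k+1}R}(x)}v,\qquad T_R=T_{R,\infty}.
$$
The class $\K$ is invariant under $K\mapsto r^\sigma K(r\,\cdot)$. Hence replacing $v$ by $v(r\,\cdot)$ and $R,R'$ by $R/r,R'/r$ multiplies both $\M^\pm_Rv$ and $T_{R,R'}[v]$ by $r^\sigma$.

\begin{lemma}
\label{lem2-1}
Let $v,v_j\in C(\R^N)$ and $g,g_j\in C(\Omega)$.
\begin{itemize}
\item[(1)] If $\M_{R'}^+v\ge-g$ in $\Omega$ and $R<R'<\infty$, then $\M_R^+v\ge-g-T_{R,R'}[v]$ in $\Omega$.
\item[(2)] Suppose that $\M_R^+v\ge-g$ in $\Omega$, that $x\in\Omega$, and that $|v(x+y)-v(x)-\xi\cdot y|\le A|y|^2$ for some $\xi,A$ and all small $y$. Then $\sup_{K\in\K}L_K^Rv(x)\ge-g(x)$.
\item[(3)] If $\M_R^+v_j\ge-g_j$ in $\Omega$, and $v_j\to v$, $g_j\to g$ locally uniformly, then $\M_R^+v\ge-g$ in $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi\in C^2$ touch $v$ from above at $x$ in $B_\delta(x)$, and let $\eps>0$. Take a smooth $\zeta$ with $v<\zeta<v+\eps$, and a cutoff $0\le\chi\le1$ that is supported in $B_\delta(x)$ and equals $1$ on $B_{\delta/2}(x)$. Then $\tilde\varphi=\chi\varphi+(1-\chi)\zeta$ touches $v$ from above at $x$ in $\R^N$, and
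$$
\tilde\varphi=\varphi\ \text{ in } B_{\delta/2}(x),\qquad\tilde\varphi\le\varphi+\eps\ \text{ in } B_\delta(x),\qquad\tilde\varphi\le v+\eps\ \text{ outside } B_\delta(x).
$$

For (1), take $\delta=R$. By \eqref{ell} and \eqref{mom},
$$
L_K^{R'}\tilde\varphi(x)\le L_K^R\varphi(x)+T_{R,R'}[v](x)+C\eps R^{-\sigma}
$$
for every $K\in\K$. Now let $\eps\to0$.

For (2), take $\varphi(x+y)=v(x)+\xi\cdot y+A|y|^2$ and $\delta$ small. Then $L_K^R\tilde\varphi(x)\le L_K^Rv(x)+CA\delta^{2-\sigma}+C\eps\delta^{-\sigma}$. Let $\eps\to0$ and then $\delta\to0$.

For (3), take $\delta=R$ and
\begin{equation}
\label{strict}
\varphi_\eps=\tilde\varphi+\eps|\cdot-x|^2 .
\end{equation}
Then $v-\varphi_\eps$ has a strict global maximum at $x$, and $\M_R^+\varphi_\eps(x)\le\M_R^+\varphi(x)+C(R)\eps$. The maximum points $x_j$ of $v_j-\varphi_\eps$ in $\overline B_{R+1}(x)$ tend to $x$. Hence $\M_R^+\varphi_\eps(x_j)\ge-g_j(x_j)$ for large $j$. Let $j\to\infty$ and then $\eps\to0$.
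\end{proof}

The equation enters the rest of the paper only through the next lemma.

\begin{lemma}
\label{lem2-2}
Let $u$ be a normalized solution to \eqref{main}, let $R>0$ and $h\ne0$, and put $\Omega=\{x:\ x,\,x\pm h\in B_1\}$. Then, with $C$ universal,
$$
\M_R^+(\Delta_hu)\ge-C(1+R^{-\sigma})|h|^\gamma\quad\text{in }\Omega .
$$
If $u$ solves \eqref{bell}, the same inequality holds for $-\Delta^2_hu$.
\end{lemma}

\begin{proof}
Consider $v=u(\cdot+h_0)-\frac1n\sum_{i=1}^nu(\cdot+h_i)$. In the first case we take $n=1$ and $(h_0,h_1)=(h,0)$, and in the second $n=2$ and $(h_0,h_1,h_2)=(0,h,-h)$. Let $\varphi$ touch $v$ from above at $x_0\in\Omega$ in $B_R(x_0)$. By \eqref{strict} we may assume that $x_0$ is a strict global maximum of $v-\varphi$. For $k\in\mathbb N$, let $(x,y_1,\dots,y_n)$ maximize
$$
u(x+h_0)-\frac1n\sum_{i=1}^nu(y_i+h_i)-\varphi(x)-k\sum_{i=1}^n|x-y_i|^2
$$
over $\overline B_{R+1}(x_0)^{n+1}$. As $k\to\infty$, all these points tend to $x_0$. Put $\bar x=x+h_0$, $\bar y_i=y_i+h_i$ and $D=\max_i|\bar x-\bar y_i|$, so that $D\to|h|$.

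Fix a large $k$. Then $u$ is touched from above at $\bar x$, and from below at each $\bar y_i$, by $C^2$ functions. Apply Definition \ref{def1} with a small radius $\delta$. In the first case, choose an almost optimal $b$ at $\bar y_1$, and then an almost optimal $a$ at $\bar x$. In the second case, choose an almost optimal $a$ at $\bar x$; the supersolution inequalities hold for every $a$. In both cases we obtain one pair $(a,b)$ such that
$$
\int_{\R^N\setminus B_\delta}G(z)\,K_{ab}(dz)+c_{ab}(\bar x)-\frac1n\sum_{i=1}^nc_{ab}(\bar y_i)\ge-\delta-C_k\delta^{2-\sigma},
$$
where
$$
G(z)=u(\bar x+z)-u(\bar x)-\frac1n\sum_{i=1}^n\bigl(u(\bar y_i+z)-u(\bar y_i)\bigr).
$$
By maximality, $G(z)\le\varphi(x+z)-\varphi(x)$ for $|z|<R$. By the normalization, $G\le2D^\gamma$ everywhere, and the terms with $c_{ab}$ add up to at most $D^\gamma$. Letting $\delta\to0$ gives $\M_R^+\varphi(x)\ge-C(1+R^{-\sigma})D^\gamma$. It remains to let $k\to\infty$.
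\end{proof}

The last lemma of this section replaces the weak Harnack inequality. It requires a lower bound on a whole ball, and its dependence on the radius is polynomial.

\begin{lemma}
\label{lem2-3}
There are universal constants $c,p>0$ with the following property. Let $0<\rho\le r\le R/4$ and $\eps\ge0$. Suppose that $w\in C(\R^N)$ satisfies $w\ge0$ in $B_{2R}(z)$ and $\M_R^-w\le\eps$ in $B_{4r}(z)$. Then
$$
\inf_{B_r(z)}w+\eps r^\sigma\ge c\Bigl(\frac\rho r\Bigr)^p\inf_{B_\rho(z)}w .
$$
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\Phi(t)=t_+^q$ and $\eta(x)=\Phi(1-|x|^2)$. We claim that, for a universal $q\ge3$,
\begin{equation}
\label{bar}
\M_S^-\eta\ge\eta\quad\text{in } B_1\setminus B_{1/4},\quad\text{for all } S\ge1 .
\end{equation}
Put $d=1-|x|^2$ and $d'=d-|y|^2$. Since $\Phi''$ is convex, Jensen's inequality gives
\begin{align*}
\Delta_y^2\eta(x)&=\Phi(d'+2x\cdot y)+\Phi(d'-2x\cdot y)-2\Phi(d)\\
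&\ge4(x\cdot y)^2\Phi''(d')-2d^q\min\{1,q|y|^2/d\}.
\end{align*}
For $|y|<d/q$ we have $d'\ge d(1-1/q)$, hence $\Phi''(d')\ge q^2d^{q-2}/3$. By \eqref{ell} and \eqref{mom},
$$
L_K^S\eta(x)\ge d^q\bigl(c(q/d)^\sigma-C(q/d)^{\sigma/2}\bigr).
$$
As $(q/d)^{\sigma/2}\ge q^{\sigma_0/2}$, \eqref{bar} follows for large $q$.

\textbf{Step 2.} Let $z=0$, $m(t)=\inf_{B_t}w$ and $\eta_0=(3/4)^q$. We show that
\begin{equation}
\label{doub}
m(2t)+\eps t^\sigma\ge c_0m(t)\quad\text{for } 0<t\le r,\qquad c_0=\eta_0/32 .
\end{equation}
We may assume that $m(2t)<\eta_0m(t)/2$. Then the minimum of $w-m(t)\eta(\cdot/4t)$ over $B_{2R}$ is less than $-\eta_0m(t)/2$. It is attained at a point $x$ with $|x|>t$ and $\eta(x/4t)>\eta_0/2$. Since $B_R(x)\subset B_{2R}$, \eqref{bar} yields $\eps\ge(4t)^{-\sigma}m(t)\eta_0/2$, and \eqref{doub} follows.

By \eqref{doub}, $m(2t)+2\eps r^\sigma\ge c_0\bigl(m(t)+2\eps r^\sigma\bigr)$. We iterate this from $t=\rho$ until the radius exceeds $r$. This proves the lemma with $p=\log_2(1/c_0)$.
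\end{proof}

\section{Lipschitz continuity of solutions}
\label{sec3}

We now give the Ishii--Lions estimate. The hypothesis \eqref{3-2} does not change when an affine function is subtracted from $u$, a fact used repeatedly in Section \ref{sec4}.

\begin{lemma}
\label{lem3-1}
Let $\theta\in[0,1)$ and $u\in C(\R^N)$. Suppose that, for all $|h|\le1$,
\begin{align}
|\Delta_hu|&\le|h|^\theta\quad\text{in }\overline B_4,\label{3-1}\\
\M_1^+(\Delta_hu)&\ge-|h|^\theta\quad\text{in } B_3.\label{3-2}
\end{align}
Then $[u]_{\theta',B_{1/2}}\le C(N,\sigma_0,\lambda,\Lambda,\theta,\theta')$ in each of the following cases:
\begin{itemize}
\item[(i)] $0<\theta'<1$ and $\theta'\le\theta+\sigma_0$;
\item[(ii)] $\theta'=1$, $\theta>0$ and $\theta+\sigma_0>1$.
\end{itemize}
\end{lemma}

\begin{proof}
With $p$ from Lemma \ref{lem2-3}, define on $[0,1]$ the increasing modulus
\begin{align*}
\omega(t)&=t^{\theta'}&&\text{in case (i)},\\
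\omega(t)&=t-\tfrac14t^{1+\kappa},\quad\kappa=\min\Bigl\{\theta,\frac{\theta+\sigma_0-1}{p+1}\Bigr\},&&\text{in case (ii)}.
\end{align*}
Fix a smooth $\psi$ with $0\le\psi\le1$, $\psi=0$ in $B_1$ and $\psi=1$ outside $B_{3/2}$. On $\overline B_4\times\overline B_1$ set
$$
\phi(x,h)=L\omega(|h|)+\psi(x)|h|^\theta,\qquad\Psi(x,h)=\Delta_hu(x)-\phi(x,h).
$$
It suffices to show that $\Psi\le0$ for a suitable $L$. Suppose that $S=\max\Psi=\Psi(\bar x,\bar h)>0$, and put $d=|\bar h|$. Then $d>0$. By \eqref{3-1}, $\bar x\in B_{3/2}$ and $L\omega(d)<1$, so that $d\le1/8$ if $L$ is large.

The function $W=S-\Psi(\cdot,\bar h)$, defined on $\R^N$ by the same formula, satisfies
\begin{equation}
\label{3-3}
W\ge0\ \text{ in } B_4,\qquad W(\bar x)=0,\qquad\M_1^-W\le Cd^\theta\ \text{ in } B_3 .
\end{equation}
The last inequality follows from \eqref{3-2} and $\M_1^+\psi\le C$.

Next we find a ball on which $W$ is large. For every $y$,
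$$
\Delta_{\bar h}u(\bar x)+\Delta_{\bar h}u(\bar x+y)=\Delta_{\bar h+y}u(\bar x)+\Delta_{\bar h-y}u(\bar x+y).
$$
Let $|y|\le d$. We use $\Psi\le S$ for both terms on the right, together with $W(\bar x)=0$, and obtain
\begin{align*}
W(\bar x+y)&\ge\phi(\bar x,\bar h)+\phi(\bar x+y,\bar h)-\phi(\bar x,\bar h+y)-\phi(\bar x+y,\bar h-y)\\
&=L\bigl(2\omega(d)-\omega(|\bar h+y|)-\omega(|\bar h-y|)\bigr)\\
&\quad+\psi(\bar x)\bigl(2d^\theta-|\bar h+y|^\theta-|\bar h-y|^\theta\bigr)\\
&\quad+\bigl(\psi(\bar x+y)-\psi(\bar x)\bigr)\bigl(d^\theta-|\bar h-y|^\theta\bigr).
\end{align*}
Now take $y\in B_{\rho d}(\bar h/2)$, where $0<\rho\le\rho_\theta$ and $\rho_\theta\le1/4$ is so small that $(\frac32+\rho_\theta)^\theta+(\frac12+\rho_\theta)^\theta\le2$. This is possible because $\theta<1$. Then the second term is nonnegative and the third is at least $-Cd^{1+\theta}$. With $z=\bar x+\bar h/2$, this gives
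\begin{equation}
\label{3-4}
\inf_{B_{\rho d}(z)}W\ge L\Bigl(2\omega(d)-\omega\bigl((\tfrac32+\rho)d\bigr)-\omega\bigl((\tfrac12+\rho)d\bigr)\Bigr)-Cd^{1+\theta}.
\end{equation}
On the other hand, $\bar x\in B_d(z)$, $B_{4d}(z)\subset B_3$ and $B_2(z)\subset B_4$. By \eqref{3-3} and Lemma \ref{lem2-3} with $r=d$ and $R=1$,
\begin{equation}
\label{3-5}
\rho^p\inf_{B_{\rho d}(z)}W\le Cd^{\theta+\sigma}.
\end{equation}

\textbf{Case (i).} By strict concavity we can fix $\rho$, depending only on $\theta$ and $\theta'$, so that the bracket in \eqref{3-4} is at least $cd^{\theta'}$. For large $L$, \eqref{3-4} and \eqref{3-5} give $Ld^{\theta'}\le Cd^{\theta+\sigma}$. Hence $L\le C$.

\textbf{Case (ii).} Since $\omega'\le1$, the bracket in \eqref{3-4} is at least $c_\kappa d^{1+\kappa}-2\rho d$, where
$$
c_\kappa=\tfrac14\bigl((\tfrac32)^{1+\kappa}+(\tfrac12)^{1+\kappa}-2\bigr)>0 .
$$
Take $\rho=\min\{\rho_\theta,c_\kappa/4\}\,d^\kappa$. As $\kappa\le\theta$, the right-hand side of \eqref{3-4} is at least $c_\kappa Ld^{1+\kappa}/4$ for large $L$. Then \eqref{3-5} gives $Ld^{1+(p+1)\kappa}\le Cd^{\theta+\sigma}$, and $L\le C$ by the choice of $\kappa$.

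In both cases, a large $L$ leads to a contradiction.
\end{proof}

\section{Gradient H\"older regularity of solutions}
\label{sec4}

We measure the distance of a function from the affine ones by
$$
\fl(U;x,r)=\min_{\ell\text{ affine}}\|U-\ell\|_{L^\infty(B_r(x))}.
$$
Let $1<\beta<2$, and suppose that $U\in C(\R^N)$ satisfies
\begin{equation}
\label{E1}
\fl(U;x,r)\le16r^\beta\quad\text{for all } r\ge1
\end{equation}
at every point $x$ of a set $G$. Let $\xi(x)$ be the slope of a best affine approximation of $U$ in $B_1(x)$. If two affine functions differ by at most $m$ on a ball of radius $r$, their slopes differ by at most $m/r$. We compare the best approximations on consecutive dyadic balls, and on $B_r(x)\subset B_{2r}(x')$ with $r\approx1+|x-x'|$. This gives, for $x,x'\in G$ and $h\in\R^N$,
\begin{equation}
\label{4-1}
|\Delta_hU(x)-\xi(x)\cdot h|\le C(1+|h|)^\beta,\qquad|\xi(x)-\xi(x')|\le C(1+|x-x'|)^{\beta-1},
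\end{equation}
where $C=C(\beta)$. Consequently,
\begin{equation}
\label{4-2}
\osc_{B_r(x)}\Delta_hU+\osc_{B_r(x)}\Delta^2_hU\le C(1+|h|)^\beta r^{\beta-1}\quad\text{if } r\ge1,\ B_r(x)\subset G .
\end{equation}

The blow-up limits will satisfy \eqref{E1} in all of $\R^N$, together with
\begin{equation}
\label{E2}
\M_R^+(\Delta_hU)\ge-T_R[\Delta_hU]\quad\text{in }\R^N,\quad\text{for all } h\in\R^N,\ R>0 .
\end{equation}
In the Bellman case they will also satisfy
\begin{equation}
\label{E3}
\M_R^+(-\Delta^2_hU)\ge-T_R[\Delta^2_hU]\quad\text{in }\R^N,\quad\text{for all } h\in\R^N,\ R>0 .
\end{equation}
By \eqref{4-2}, the tails are finite and continuous when $\beta<1+\sigma$. Condition \eqref{E2} is preserved by translations, dilations, multiplication by positive constants and addition of affine functions. We denote by $\mathcal P^\pm$ the second order Pucci operators with ellipticity constants $\lambda$ and $6\Lambda$.

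\begin{lemma}
\label{lem4-1}
Let $1<\beta<1+\sigma_0$ and $\gamma\in[0,1]$. Let $u_j$ be normalized solutions to equations of the form \eqref{main}, of orders $\sigma_j\ge\sigma_0$ with $\beta\le\sigma_j+\gamma$. Assume that either $\sigma_j=\sigma$ for all $j$, or $\sigma_j\to2$. If $\|u_j\|_{C^\beta(B_{1/2})}\to\infty$, the value $\infty$ being allowed, then there is a non-affine $U\in C(\R^N)$ that satisfies \eqref{E1} for all $x$ and has the following properties.
\begin{itemize}
\item[(i)] If $\sigma_j=\sigma$, then \eqref{E2} holds. If in addition all the equations are of the form \eqref{bell}, then \eqref{E3} holds.
\item[(ii)] If $\sigma_j\to2$, then $\mathcal P^+(D^2\Delta_hU)\ge0$ in $\R^N$ in the viscosity sense, for all $h$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $d(x)=1-|x|$ and
$$
\Theta_j(\eps)=\sup\bigl\{s^{-\beta}\fl(u_j;x,sd(x)):\ x\in B_1,\ s\ge\eps\bigr\}\le\eps^{-\beta}.
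$$
A bound on $\sup_\eps\Theta_j(\eps)$ implies a bound on $\|u_j\|_{C^\beta(B_{1/2})}$, by the standard characterization of $C^{1,\beta-1}$ through affine approximation. Hence there are $\eps_j>0$ with $\Theta_j:=\Theta_j(\eps_j)\to\infty$. Choose $x_j\in B_1$ and $s_j\ge\eps_j$ such that
$$
\fl(u_j;x_j,r_j)\ge\tfrac12\Theta_js_j^\beta,\qquad\text{where } r_j=s_jd_j,\ d_j=d(x_j).
$$
Since $|u_j|\le1$, we have $s_j\to0$. Let $\ell_j$ be a best affine approximation of $u_j$ in $B_{r_j}(x_j)$, and put
$$
U_j(x)=\frac{(u_j-\ell_j)(x_j+r_jx)}{\Theta_js_j^\beta},\qquad R_j=\frac1{8s_j}.
$$
Then $\fl(U_j;0,1)\ge\frac12$ and $|U_j|\le1$ in $B_1$. If $|x|<4R_j$, the point $x'=x_j+r_jx$ satisfies $d_j/2\le d(x')\le2d_j$. For $r\ge1$ we then have $2rr_j\ge\eps_jd(x')$, and so
$$
\fl(U_j;x,r)\le\frac{\fl(u_j;x',2rr_j)}{\Theta_js_j^\beta}\le(4r)^\beta\le16r^\beta .
$$
Thus \eqref{4-1} and \eqref{4-2} hold for $U_j$ with $G=B_{4R_j}$. In particular, $|U_j(x)|\le C(1+|x|)^\beta$.

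\textbf{Step 2.} We apply Lemma \ref{lem2-2} with radius $r_jR_j=d_j/8$ and rescale. For $|h|<R_j$ this gives, in $B_{R_j}$,
$$
\M_{R_j}^+(\Delta_hU_j)\ge-C\frac{r_j^{\sigma_j}d_j^{-\sigma_j}(r_j|h|)^\gamma}{\Theta_js_j^\beta}\ge-\frac{C|h|^\gamma}{\Theta_j},
$$
where we used $\beta\le\sigma_j+\gamma$. By Lemma \ref{lem2-1}(1), for $R<R_j$,
\begin{equation}
\label{4-3}
\M_R^+(\Delta_hU_j)\ge-\frac{C|h|^\gamma}{\Theta_j}-T_{R,R_j}[\Delta_hU_j]\quad\text{in } B_{R_j}.
\end{equation}
In the Bellman case the same holds for $-\Delta_h^2U_j$. By \eqref{4-2}, the $k$-th term of the tail is at most $C(h,R)(2-\sigma_j)2^{-k(1+\sigma_0-\beta)}$, and for $R=1$, $|h|\le1$ the constant does not depend on $h$.

Lemma \ref{lem3-1}(i), with $\theta=0$ and arbitrary centers, now shows that the $U_j$ are locally equicontinuous. A subsequence converges locally uniformly to a function $U$ that satisfies \eqref{E1} everywhere and $\fl(U;0,1)\ge\frac12$. If $\sigma_j=\sigma$, the tails converge locally uniformly by dominated convergence. Then (i) follows from \eqref{4-3} and Lemma \ref{lem2-1}(3).

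\textbf{Step 3.} Let $\sigma_j\to2$. For $R=1$, the right-hand side of \eqref{4-3} tends to zero. For $K\in\K(\sigma_j,\lambda,\Lambda)$, the matrix $A_K=\int_{B_1}y\otimes y\,K(dy)$ has eigenvalues in $[\lambda,6\Lambda]$. For $\varphi\in C^2$, Taylor's formula and \eqref{mom} give
$$
L_K^1\varphi=\tfrac12\operatorname{tr}(A_KD^2\varphi)+o(1)\quad\text{as } j\to\infty,
$$
locally uniformly in $x$ and uniformly in $K$. The function $\varphi_\eps$ in \eqref{strict} has Hessian $D^2\varphi(x)+2\eps I$ at the contact point. Hence the argument for Lemma \ref{lem2-1}(3) gives (ii).
\end{proof}

It remains to show that such limits are affine when $\beta$ is close to $1$. The first step is the bootstrap from boundedness to Lipschitz continuity. For a locally Lipschitz $U$ we write $\osc_EDU$ for the diameter of the essential range of $DU$ on $E$. It equals the supremum over unit vectors $e$ of the essential oscillation of $\partial_eU$.

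\begin{lemma}
\label{lem4-2}
Let $1<\beta<1+\sigma_0$. If $U\in C(\R^N)$ satisfies \eqref{E2}, and \eqref{E1} for all $x$, then $U$ is locally Lipschitz and
$$
\osc_{B_r(x)}DU\le Cr^{\beta-1}\quad\text{for all } x\in\R^N,\ r\ge1 .
$$
\end{lemma}

\begin{proof}
Consider the statement
\begin{equation}
\label{4-4}
|\Delta_hU(x)-\xi(x)\cdot h|\le C_\theta|h|^\theta\quad\text{for all } x\in\R^N,\ |h|\le1 .
\end{equation}
It holds for $\theta=0$ by \eqref{4-1}. Suppose that it holds for some $\theta\in[0,1)$. With \eqref{4-1} it gives $\osc_{B_r(x)}\Delta_hU\le C|h|^\theta r^{\beta-1}$ for $r\ge1$, and hence $T_1[\Delta_hU]\le C|h|^\theta$. Therefore $x\mapsto C^{-1}\bigl(U(x_0+x)-\xi(x_0)\cdot x\bigr)$ satisfies \eqref{3-1} and \eqref{3-2}, with $C$ independent of $x_0$. It follows that \eqref{4-4} holds for every exponent $\theta'$ allowed in Lemma \ref{lem3-1}. After finitely many applications of case (i) and one of case (ii), we reach \eqref{4-4} with exponent $1$. Thus $|DU-\xi|\le C$ almost everywhere, and \eqref{4-1} concludes the proof.
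\end{proof}

The next lemma is the core of the section.

\begin{lemma}
\label{lem4-3}
There are universal constants $\bar\alpha\in(0,\sigma_0/2]$ and $c_1\in(0,\frac12)$ with the following property. If $U$ is locally Lipschitz in $\R^N$, satisfies \eqref{E2}, and
$$
\osc_{B_r}DU\le r^{\bar\alpha}\quad\text{for all } r\ge1,
$$
then $\osc_{B_1}DU\le1-c_1$. The same holds for every smaller $\bar\alpha>0$.
\end{lemma}

\begin{proof}
After subtracting a linear function we have
\begin{equation}
\label{4-5}
|DU(x)|\le\max\{1,|x|\}^{\sigma_0/2}\quad\text{for a.e. } x .
\end{equation}
Until $\bar\alpha$ is chosen at the end, all constants are derived from \eqref{4-5} and \eqref{E2} only.

\textbf{Step 1.} We find a ball $B_{\rho_1}(z)\subset B_1$, with $\rho_1$ universal, and a vector $\xi$ such that
\begin{equation}
\label{4-6}
|DU-\xi|\le\tfrac18\quad\text{a.e. in } B_{\rho_1}(z).
\end{equation}

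Given $J\ge8$ and $\eps\in(0,1)$, there is $r_0=r_0(N,J,\eps)>0$ with the following property. For every $1$-Lipschitz function $U$ on $B_1$ there are $r\ge r_0$, a ball $B_{Jr}(z)\subset B_1$ and an affine function $\ell$ with $|D\ell|\le1$, such that
$$
|U-\ell|\le\eps r\quad\text{in } B_{Jr}(z).
$$
Indeed, otherwise we take counterexamples for $r_0=1/j$ that vanish at the origin, and pass to a uniform limit. By Rademacher's theorem, the limit admits such a ball with error $\eps r/2$. The same ball then works for all large $j$, a contradiction.

Put $V(x)=r^{-1}(U-\ell)(z+rx)$ and $\theta=1-\sigma_0/2$. In $B_J$ we have $|V|\le\eps$ and $|DV|\le2$. Hence, for $|h|\le1$,
$$
|\Delta_hV|\le2\min\{\eps,|h|\}\le2\eps^{1-\theta}|h|^\theta\quad\text{in } B_{J-1}.
$$
By \eqref{4-5}, we also have $|\Delta_hV(x)|\le C|h|(1+|x|)^{\sigma_0/2}$ for all $x$. It follows that
$$
T_1[\Delta_hV]\le C\bigl(\eps^{1-\theta}+J^{-\sigma_0/2}\bigr)|h|^\theta\quad\text{in } B_3 .
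$$
Since $V$ satisfies \eqref{E2}, Lemma \ref{lem3-1}(ii) gives $|DV|\le C(\eps^{1-\theta}+J^{-\sigma_0/2})$ in $B_{1/2}$. We fix universal $\eps$ and $J$ that make this at most $\frac18$. Then \eqref{4-6} holds with $\xi=D\ell$ and $\rho_1=r_0/2$.

\textbf{Step 2.} Let $R\ge8$ and let $e$ be a unit vector. Denote by $a^+$ and $a^-$ the essential supremum and infimum of $\partial_eU$ in $B_{3R}$. If $a^+-a^-\le\frac12$, there is nothing to prove for this direction. Otherwise, replacing $e$ by $-e$ if necessary, we may assume that $\xi\cdot e\le a^+-\frac14$. For $0<t<\rho_1/2$ consider
$$
w=a^+-t^{-1}\Delta_{te}U .
$$
Then $w\ge0$ in $B_{2R}(z)$, and $w\ge\frac18$ in $B_{\rho_1/2}(z)$ by \eqref{4-6}. By \eqref{E2} and \eqref{4-5}, $\M_R^-w\le CR^{-\sigma_0/2}$ in $B_8(z)$. Lemma \ref{lem2-3} with $r=2$ yields
$$
\inf_{B_1}w\ge\inf_{B_2(z)}w\ge4c_1-CR^{-\sigma_0/2}
$$
for a universal $c_1\in(0,\frac12)$. Fix a universal $R$ such that the right-hand side is at least $2c_1$. Letting $t\to0$, we get $\partial_eU\le a^+-2c_1$ a.e. in $B_1$. Therefore
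$$
\osc_{B_1}\partial_eU\le a^+-a^--2c_1\le(3R)^{\bar\alpha}-2c_1\le1-c_1,
$$
provided that $\bar\alpha$ is small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
We may assume that $u$ is normalized.

Let $\beta<1$. If $\beta\le\gamma$, there is nothing to prove. Otherwise, by Lemma \ref{lem2-2}, the functions $x\mapsto C^{-1}u(x_0+x/20)$ with $x_0\in B_{1/2}$ satisfy \eqref{3-1} and \eqref{3-2} with $\theta=\gamma$. The estimate follows from Lemma \ref{lem3-1}(i), applied with $\theta'=\beta$ and with $\min\{\sigma,1\}$ in place of $\sigma_0$.

Now let $\beta>1$. The classical Krylov--Safonov theorem \cite[Section 4.3]{CC95} provides $\alpha_0=\alpha_0(N,\lambda,\Lambda)>0$ such that
\begin{equation}
\label{KS}
[v]_{\alpha_0,B_{r/2}}\le Cr^{-\alpha_0}\osc_{B_r}v
\end{equation}
for every continuous $v$ with $\mathcal P^-(D^2v)\le0\le\mathcal P^+(D^2v)$ in $B_r$ in the viscosity sense. We use it only for the uniformity as $\sigma\to2$. Take $\bar\alpha<\alpha_0$ as in Lemma \ref{lem4-3}. If the estimate fails for a fixed $\sigma$, or if its constant is unbounded as $\sigma\to2$, then Lemma \ref{lem4-1} produces a non-affine function $U$.

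In case (i) of that lemma, the number
$$
A=\sup_{r\ge1}r^{-\bar\alpha}\osc_{B_r}DU
$$
is finite by Lemma \ref{lem4-2}, and it is positive. For each $r\ge1$ we apply Lemma \ref{lem4-3} to $U(r\,\cdot)/(Ar^{1+\bar\alpha})$. This gives $A\le(1-c_1)A$, a contradiction.

In case (ii), $-\Delta_hU$ is a translate of $\Delta_{-h}U$. Hence $\Delta_hU$ satisfies both Pucci inequalities in $\R^N$. By \eqref{KS} and \eqref{4-2}, with $r\to\infty$, it is constant for each $h$. Then $U-U(0)$ is additive and continuous, so $U$ is affine. This is again a contradiction.
\end{proof}

\section{$C^{\sigma+\alpha}$-regularity of solutions}
\label{sec5}

In this section $\sigma\in(1,2)$ is fixed and $\sigma_0=1$. Constants may depend on $\sigma$. We first show that blow-up limits of Bellman equations are convex.

\begin{lemma}
\label{lem5-1}
Let $1<\beta<2$. If $U\in C(\R^N)$ satisfies \eqref{E2}, \eqref{E3}, and \eqref{E1} for all $x$, then $U$ is convex.
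\end{lemma}

\begin{proof}
Fix $h$. The function $-\Delta_h^2U$ is bounded by \eqref{E1} and globally Lipschitz by Lemma \ref{lem4-2}. Suppose that its supremum $S$ is positive, and put $W=S+\Delta_h^2U\ge0$. By \eqref{E3}, $\M_R^-W\le C_hR^{-\sigma}$ in $\R^N$ for all $R$.

If $W(z)=m>0$, then $W\ge m/2$ in $B_\rho(z)$ with $\rho=\min\{1,m/C_h\}$, after enlarging $C_h$. Lemma \ref{lem2-3} with $R\to\infty$ gives
$$
W\ge\frac{cm}2\Bigl(\frac\rho r\Bigr)^p\quad\text{in } B_r(z),\quad\text{for all } r\ge1 .
$$
Take points $x_j$ with $W(x_j)\to0$. The last inequality shows that $\sup_{B_r(x_j)}W\to0$ for every $r$. Hence, for each $n\in\mathbb N$,
$$
-\Delta^2_{nh}U(x_j)=-\sum_{|k|<n}(n-|k|)\,\Delta_h^2U(x_j+kh)\longrightarrow n^2S\quad\text{as } j\to\infty .
$$
By \eqref{E1}, the left-hand side is at most $C(1+n|h|)^\beta$. This is impossible for large $n$, because $\beta<2$. Thus $\Delta_h^2U\ge0$ for all $h$, and $U$ is convex.
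\end{proof}

Convex limits are classified using \eqref{E2} alone.

\begin{lemma}
\label{lem5-2}
There is $\alpha_*=\alpha_*(N,\sigma,\lambda,\Lambda)\in(0,2-\sigma)$ with the following property. Let $1<\beta\le\sigma+\alpha_*$. If $U$ is convex and satisfies \eqref{E2}, and \eqref{E1} for all $x$, then $U$ is affine.
\end{lemma}

\begin{proof}
A continuous function is touched from above by a paraboloid at some point, in a neighbourhood of that point. We move such a point to the origin and subtract the supporting plane of $U$ there. Then $U\ge0$ in $\R^N$, and $U(y)\le A|y|^2$ for small $y$. Put
$$
E(t)=\max_{\overline B_t}U,\qquad e_k=2^{-k\sigma}E(2^k),\qquad F_k=\sum_{j\le k}e_j\qquad(k\in\mathbb Z).
$$
The series converges because $\sigma<2$. By \eqref{4-1}, $\sup_{k\ge0}2^{-k\alpha_*}F_k<\infty$. Fix $k\in\mathbb Z$ and let $r=2^k$.

\textbf{Step 1.} We show that there are $n\in\mathbb N$ and $c>0$, depending only on $\sigma,\lambda,\Lambda$, such that
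\begin{equation}
\label{5-1}
L_K^rU(0)\ge cF_{k-n}\quad\text{for all } K\in\K .
\end{equation}
By \eqref{mom} we can fix $n$ so that
$$
\int_{\R^N}\min\{|y|^2,\tau^2\}\,K(dy)\le\frac\lambda2(2^n\tau)^{2-\sigma}\quad\text{for all }\tau>0 .
$$
Then \eqref{ell} implies, for every unit vector $\nu$,
\begin{equation}
\label{5-2}
K\bigl(\{y\in B_{2^n\tau}:\ |\nu\cdot y|\ge\tau\}\bigr)\ge\frac\lambda2(2^n\tau)^{-\sigma}.
\end{equation}
Let $\tau=2^j$ with $j\le k-n$ and $E(\tau)>0$. Choose $y_0\in\overline B_\tau$ with $U(y_0)=E(\tau)$, and let $\nu$ be the direction of a subgradient of $U$ at $y_0$. This subgradient is not zero, since $U(y_0)>U(0)$. By convexity, $U(y)\ge E(\tau)$ whenever $\nu\cdot y\ge\tau$. Hence $\Delta_y^2U(0)\ge E(\tau)$ on the set in \eqref{5-2}. That set lies in $B_{2^{j+n}}\setminus B_{2^j}$, so each point belongs to at most $n$ of these sets. Summing over $j$ gives \eqref{5-1}.

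\textbf{Step 2.} We find $h\in B_r$ such that
\begin{equation}
\label{5-3}
L_K^rU(h)\le Ce_{k+1}\quad\text{for all } K\in\K .
\end{equation}
Let $h$ maximize $U(x)-2E(2r)r^{-2}|x|^2$ over $\overline B_{2r}$, with $h=0$ if $E(2r)=0$. The maximum is nonnegative, so $|h|^2\le r^2/2$. Thus $U$ is touched from above at $h$ in $B_r(h)$ by a paraboloid, and
$$
0\le\Delta^2_yU(h)\le4E(2r)r^{-2}|y|^2\quad\text{for } |y|<r .
$$
Now \eqref{5-3} follows from \eqref{mom}.

\textbf{Step 3.} At both $0$ and $h$, the function $U$ lies locally between its tangent plane and a paraboloid. Therefore Lemma \ref{lem2-1}(2) applies to $\Delta_hU$ at the origin, and \eqref{E2} gives
$$
\sup_{K\in\K}\bigl(L_K^rU(h)-L_K^rU(0)\bigr)\ge-T_r[\Delta_hU](0).
$$
By convexity, $U$ has Lipschitz constant at most $E(2t)/t$ in $B_t$. Since $|h|<r$, we obtain $T_r[\Delta_hU](0)\le C\sum_{i\ge0}2^{-i}e_{k+i+3}$. We combine this with \eqref{5-1}, \eqref{5-3} and $e_{k+1}\le16e_{k+3}$. For some $C_2=C_2(N,\sigma,\lambda,\Lambda)$,
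$$
F_{k-n}\le C_2\sum_{i\ge0}2^{-i-1}e_{k+i+3}\le C_2\sum_{i\ge0}2^{-i-1}\bigl(F_{k+i+3}-F_{k-n}\bigr).
$$
Put $\mu=C_2/(1+C_2)<1$. After shifting the index, this reads
$$
F_k\le\mu\sum_{i\ge0}2^{-i-1}F_{k+n+i+3}\quad\text{for all } k\in\mathbb Z .
$$
Choose $\alpha_*\in(0,2-\sigma)$ so small that
$$
\mu':=\mu\sum_{i\ge0}2^{-i-1}2^{(n+i+3)\alpha_*}<1 .
$$
Then the finite number $Q=\sup_{k\ge0}2^{-k\alpha_*}F_k$ satisfies $Q\le\mu'Q$. Hence $Q=0$ and $U\equiv0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Take $\alpha_*$ from Lemma \ref{lem5-2}, and let $\beta=\sigma+\gamma\in(1,2)$. If the estimate fails, there are normalized solutions $u_j$ to equations of the form \eqref{bell} with $\|u_j\|_{C^\beta(B_{1/2})}\to\infty$. Lemma \ref{lem4-1}(i), with $\sigma_0=1$, provides a non-affine $U$ that satisfies \eqref{E1}, \eqref{E2} and \eqref{E3}. This function is convex by Lemma \ref{lem5-1}, and hence affine by Lemma \ref{lem5-2}. The contradiction proves the theorem.
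\end{proof}

\end{document}
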